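\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,xspace,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\CDlin}{\textsc{Constant-Delay}$_{lin}$\xspace}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\Ex}{\mathbb E}

\title{Unconditional lower bounds for constant delay query enumeration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A query is in \CDlin if, after a linear time precomputation, its answers can
be listed with constant delay and constant extra memory. The known results
excluding conjunctive queries from this class rest on unproven hypotheses,
such as the hardness of finding triangles. We prove lower bounds that need no
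hypothesis. A join query without self-joins is in \CDlin if and only if it is
acyclic. A query listing cycles of length four can be evaluated in time linear
in its input and output, but is not in \CDlin, which proves a conjecture of
Kazana and Segoufin. We also classify the conjunctive queries without
self-joins that can be enumerated in a given lexicographic order from an index
of linear size. The lower bounds hold in the cell probe model, however much
time is spent on building the index.
\end{abstract}

\section{Introduction.}

The set of answers to a query can be much larger than the database. The best
one can then hope for is to read the database, build an index in linear time,
and obtain the answers from this index one after the other at constant cost
each. Durand and Grandjean~\cite{DG07} turned this into the complexity class
\CDlin. In this class the enumeration uses only a constant amount of extra
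memory, so that the index is a compressed form of the set of answers and the
enumeration is a cursor moving through it.

Much is known about what the class contains. It contains all first-order
queries over structures of bounded degree~\cite{DG07,KS11} and, more
generally, of bounded expansion~\cite{KS20}. Over structures of low
degree~\cite{DSS22} and over nowhere dense classes~\cite{SSV22}, constant
delay is reached after a precomputation in time $O(n^{1+\varepsilon})$. Over
arbitrary structures, the class contains the free-connex acyclic conjunctive
queries~\cite{BDG07}.

The knowledge of what it does not contain is conditional. Bagan, Durand and
Grandjean~\cite{BDG07} and Brault-Baron~\cite{BB13} excluded all other
conjunctive queries without self-joins, assuming that Boolean matrix
multiplication and the detection of triangles and hypercliques are hard
(see~\cite{BGS20}). Unconditional bounds exist for particular kinds of
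indexes, such as factorised representations~\cite{OZ15,BV23} and, for related
reporting problems, pointer structures~\cite{AN16}. As far as we know, no
first-order query had been proved to lie outside \CDlin. A closely related
question was raised by Kazana and Segoufin~\cite{KS11}, who conjectured that
evaluating a query in time linear in its input and output is strictly easier
than enumerating it in \CDlin. For artificial enumeration problems such a
separation follows from the time hierarchy theorem, by attaching one hard bit
to many outputs. That argument says nothing about first-order queries.

In this paper we prove unconditional lower bounds. We show that a join query
without self-joins is in \CDlin exactly when it is acyclic, and we prove the
conjecture of~\cite{KS11} with a conjunctive query of four atoms. For
enumeration in lexicographic order we obtain a classification that also covers
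projections. Finally we show that the linear precomputation
of~\cite{DG07,KS11} cannot be extended from bounded degree to low degree. Our
bounds put no limit on the precomputation time and allow an index of size
$n^{1+o(1)}$. Unlike the conditional bounds, they do use the limit on the
memory of the enumeration phase.

The usual tool against static data structures is cell
sampling~\cite{PTW10,Larsen12}: a small sample of the cells answers many
queries, and so reveals too much about the input. This tool also bounds the
size of certificates~\cite{WY14}, and for that reason it does not suffice
here. A triangle is certified by its three edges, and a sample that stores
some of the edges already certifies many triangles. What has to be shown is
that the triangles cannot be \emph{found}. We cut the enumeration into short
runs and split the cells and tuples of each run into clusters, by minimising an
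entropy. A random sample of clusters then contains many complete runs. On the
other hand, after a mild conditioning the sampled clusters are nearly
independent, and independent clusters almost never fit together into cycles.

Two ingredients are borrowed from other areas. The conditioning is the
``pinning'' argument of Montanari~\cite{Montanari08} and of Raghavendra and
Tan~\cite{RT12}. The way we isolate what the conditioning reveals is the
density-restoring partition of~\cite{GPW17}, in the form used in~\cite{KZ24}.

\section{Definitions.}

\subsection{Structures and conjunctive queries.}

Structures are finite and relational, and their domain is an initial segment
of the integers. A \emph{fact} is an expression $R(\bar c)$, where $R$ is a
relation symbol and $\bar c$ is a tuple of elements. We write $F\subseteq\cA$
if all facts in the set $F$ hold in $\cA$. The size $\|\cA\|$ is the number of
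elements plus the number of facts of $\cA$. The degree of $\cA$ is the maximal
degree of its Gaifman graph.

A \emph{conjunctive query} $\phi(x_1,\dots,x_k)$, with $k\ge1$, is a
conjunction of relational atoms in which the variables other than
$x_1,\dots,x_k$ are existentially quantified. Its set of answers over $\cA$ is
$\phi(\cA)$. It is a \emph{join query} if no variable is quantified, and it is
\emph{self-join-free} if no relation symbol occurs twice. The
\emph{hypergraph} of $\phi$ has the variables as vertices and the variable sets
of the atoms as edges. Two variables are \emph{adjacent} if they lie in a
common edge. Paths, cycles, cliques and connectivity refer to this adjacency.
A hypergraph is \emph{acyclic} if it has no chordless cycle of length at least
four and each of its cliques is contained in an edge. This is equivalent to
having a join tree~\cite{BFMY83}. The \emph{free part} of $\phi$ is obtained
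by deleting the quantified variables from the hypergraph.

For $i\le k$, let $V_i$ be the set of variables $x_j$ with $j<i$ that are
joined to $x_i$ by a path with no inner vertex among $x_1,\dots,x_i$. We call
$\phi$ \emph{well ordered} if for every $i$ some atom contains all of
$V_i\cup\{x_i\}$. This is the condition under which the factorised
representation~\cite{OZ15} along the order $x_1,\dots,x_k$ has linear size.
See~\cite{CTGKR23} for the related notion of a disruptive trio.

\subsection{Model of computation and results.}

We use Random Access Machines whose registers and addresses have
$O(\log\|\cA\|)$ bits. A query $\phi$ is in \CDlin over a class of structures
if $\phi(\cA)$ can be listed in two phases. The first one takes time
$O(\|\cA\|)$. The second one reads the memory left by the first, writes only in
a constant number of registers, and outputs every answer exactly once, with
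constant delay. When no class is mentioned, all structures are allowed.

We prove our bounds in the stronger cell probe model~\cite{Yao81}. A
\emph{word} has $w$ bits. An \emph{index} maps each $w$-bit address to a word,
and its \emph{size} is the number of addresses with nonzero content. An
\emph{enumerator with memory $s$} is a deterministic automaton with at most
$2^{sw}$ states. Depending on its state, it halts, or outputs a tuple and
changes state, or \emph{probes} an address and moves to a state that may depend
on the word found there. The transitions are arbitrary.

A \emph{compact scheme} for $\phi$ assigns to every structure $\cA$, in an
arbitrary way, an initial state and an index of size $\|\cA\|^{1+o(1)}$, with
$w=O(\log\|\cA\|)$. From these an enumerator with constant memory, depending
only on $\|\cA\|$, must output every answer exactly once using
$O(|\phi(\cA)|+1)$ probes in total. Every query in \CDlin has a compact scheme:
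the index is the memory after the first phase, input included, and the state
consists of the program counter, the written registers and the answer being
produced.

\begin{thm}\label{thm-join}
A self-join-free conjunctive query whose free part is not acyclic has no
compact scheme. A self-join-free join query is in \CDlin if and only if it is
acyclic.
\end{thm}

\begin{thm}\label{thm-conj}
The query
\[
\phi_\square(x,y,x',y')=E(x,y)\wedge E(x',y)\wedge E(x,y')\wedge E(x',y')
\]
can be evaluated in time $O(\|\cA\|+|\phi_\square(\cA)|)$. It can even be
enumerated with constant delay after a linear time precomputation, if the
enumeration may write in a linear amount of memory. But it has no compact
scheme, and so it is not in \CDlin.
\end{thm}

\begin{thm}\label{thm-lex}
A self-join-free conjunctive query has a compact scheme that outputs the
answers in lexicographic order if and only if it is well ordered. In that case
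an index of linear size gives constant delay. If the query is acyclic, the same
condition characterises membership in \CDlin with lexicographic output.
\end{thm}

\begin{thm}\label{thm-sparse}
\begin{enumerate}[(i)]
\item The triangle query $R_1(x,y)\wedge R_2(y,z)\wedge R_3(z,x)$ is not in
\CDlin over the structures with domain $A$ and degree at most
$2^{(\log_2|A|)^{4/5}}$.
\item If a class of graphs is closed under subgraphs and is not nowhere dense,
then some first-order query has no compact scheme over the coloured graphs of
this class.
\end{enumerate}
\end{thm}

\section{The lower bound.}

A join query $\chi$ is \emph{uniform} if it is connected, it has at least two
atoms, all atoms consist of the same number $r\ge2$ of distinct variables, and
no two atoms have the same set of variables. Self-joins are allowed. A variable
is \emph{shared} if it occurs in at least two atoms, and \emph{private}
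otherwise. At least one variable is shared. An enumeration is \emph{grouped} if
answers that agree on all private variables are output consecutively. If all
variables are shared, every enumeration is grouped.

In this section we fix a uniform query $\chi$ with $k$ variables and $a$ atoms.
Logarithms are natural. Constants in $O(\cdot)$ depend only on $\chi$, and
$o(\cdot)$ refers to $N\to\infty$, uniformly in the other parameters.

\subsection{Random structures.}

For integers $b,N\ge1$ let
\[
p=N^{-1/(4a)},\qquad n=b\,pN^r,\qquad m=b\,p^aN^k=bN^{k-1/4}.
\]
Take a domain made of $b$ blocks of $N$ elements. Include each fact over $r$
distinct elements of a common block independently with probability $p$. We
write $\Pr_0$ for this distribution. Since $\chi$ is connected, every answer
lies within one block. An answer is \emph{injective} if its $k$ entries are
distinct. It then uses $a$ facts, with pairwise different sets of elements. At
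most $k^2bN^{k-1}$ answers are not injective. For a fact $f$, let $\deg(f)$ be
the number of injective answers that use $f$.

\begin{lem}\label{lem-typical}
There is a constant $C$ such that for large $N$, with probability at least
$1/2$, we have $\|\cA\|\le Cn$, $\ m/2\le|\chi(\cA)|\le2m$ and
$\sum_f\deg(f)^2\le Cm^2/n$.
\end{lem}

\begin{proof}
The expected size is $O(n)$. The number of injective answers has mean
$(1-o(1))m$. Its variance is at most the number of pairs of candidate answers
with a common element, which is at most $k^2bN^{2k-1}=o(m^2)$. The other
answers number $o(m)$.

The sum $\sum_f\deg(f)^2$ counts pairs of injective answers together with a
common fact. There are $O(bN^{2k-r})$ candidates in which the two answers have
exactly $r$ common elements. Each of them requires $2a-1$ distinct facts. There
are $O(bN^{2k-r-1})$ other candidates. As $p^{2a-1}\ge1/N$, the expectation of
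the sum is $O(b\,p^{2a-1}N^{2k-r})=O(m^2/n)$. We conclude by the inequalities
of Chebyshev and Markov.
\end{proof}

We call the structures with these three properties \emph{typical}. All our
lower bounds follow from the next statement.

\begin{prop}\label{prop-main}
There is $c>0$ such that the following holds for all large $N$, all integers
$b,s,t\ge1$ and $w\ge\log_2(bN)$, and all $\kappa\ge1$. Fix an enumerator with
memory $s$ and word size $w$. Suppose that every typical structure $\cA$ has an
initial state and an index of size at most $\kappa n$ from which the enumerator
produces a grouped enumeration of $\chi(\cA)$, without repetition, using at
most $tm$ probes. Then
\begin{equation}\label{eq-main}
t\left(\frac{sw}{\log N}\right)^{k}\log(\kappa w)\ \ge\ c\log N .
\end{equation}
\end{prop}

The proof uses three classical facts.
\begin{enumerate}[(F1)]
\item Among $k!\,\ell^k$ distinct $k$-tuples there are $\ell$ that form a
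\emph{sunflower}: in each coordinate their entries are all equal or pairwise
distinct. This is the lemma of~\cite{ER60}, applied to sets of pairs
(coordinate, entry).
\item If the vertices of a graph with independence number $\alpha$ have weights
$W_u\ge0$, then $(\sum_uW_u)^2\le\alpha\sum W_uW_v$, where the last sum ranges
over the ordered pairs of equal or adjacent vertices~\cite{MS65}.
\item For distributions $\mu,\mu'$ on a finite set and a real function $M$, we
have $\Ex_\mu M\le D(\mu\|\mu')+\log\Ex_{\mu'}e^M$, where $D$ is the relative
entropy~\cite[Chapter~4]{BLM13}.
\end{enumerate}

Let $C_0\ge1$ be a constant depending only on $\chi$, to be specified in the
proof of Lemma~\ref{lem-count}. Set
\[
\ell=\left\lceil\frac{8a^2C_0\,sw}{\log N}\right\rceil,\qquad
T=k!\,\ell^k,\qquad q=8tT+a\ell,\qquad K=\lfloor n/w^{11}\rfloor .
\]
From now on we assume the hypotheses of Proposition~\ref{prop-main} and that
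\eqref{eq-main} fails. Then
\begin{equation}\label{eq-small}
q\log(\kappa w)\le\eta\log N ,
\end{equation}
where the constant $\eta>0$ can be made as small as we wish by decreasing $c$.
In particular $T\le q\le q\log q\le\log N\le w\le N^\eta$ and $K\ge N$.

\subsection{Runs and clusters.}

Fix a typical structure $\cA$. Cut the computation of the enumerator after
every $T$-th output. This gives at least $m/(2T)-1$ segments with $T$ answers
each. We discard the following segments.
\begin{itemize}
\item Those with more than $8tT$ probes. There are at most $m/(8T)$.
\item Those with an answer that is not injective, and those in which a private
variable changes its value. Since the enumeration is grouped, there are
$O(bN^{k-1})=o(m/T)$.
\item Those with an injective answer using a fact $f$ such that
$\deg(f)>m/(4TK)$. There are at most
$(4TK/m)\sum_f\deg(f)^2=O(TKm/n)=o(m/T)$.
\end{itemize}
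The remaining segments are the \emph{runs} of $\cA$. There are at least
$m/(4T)$ of them. Let $\nu$ be the uniform distribution on the runs. In each
run we use (F1) to \emph{select} $\ell$ answers forming a sunflower. A variable
that is not constant on them is a \emph{petal variable} of the run. There is at
least one petal variable, and every petal variable is shared.

A \emph{cell} is a pair (address, content) of the index with nonzero content.
It is \emph{popular} if it is probed by more than a fraction $1/K$ of the runs.
There are at most $qK$ popular cells. The \emph{items} of a run are the
unpopular cells that it probes and the facts used by its selected answers. A
run has at most $q$ items. As no answer is repeated,
\begin{equation}\label{eq-fact}
\nu(\text{runs having the fact $f$ as an item})\le 4T\deg(f)/m .
\end{equation}
It follows that every item, whether a cell or a fact, belongs to at most a
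fraction $1/K$ of the runs.

We shall partition the items of each run $\rho$ into a family $P(\rho)$ of
nonempty sets, called \emph{clusters}. For a set $z$ of items, $\nu[z]$ is the
fraction of runs $\rho$ with $z\in P(\rho)$. For a family $I$ of such sets,
$\nu[I]$ is the fraction of runs with $I\subseteq P(\rho)$. Note that
$\nu[z]\le1/K$ and $\sum_z\nu[z]\le q$. A run is \emph{separated} if the facts
of each of its selected answers lie in pairwise different clusters.

\begin{lem}\label{lem-cluster}
The partitions can be chosen so that at least $3/4$ of the runs are separated
and, for every nonempty family $I$,
\begin{equation}\label{eq-spread}
K\nu[I]\ \le\ eq\prod_{z\in I}\frac{K\nu[z]}{q}.
\end{equation}
\end{lem}

\begin{proof}
Let $\psi(x)=x\log(eq/(Kx))$, with $\psi(0)=0$. This function is concave, hence
subadditive, and $\psi'(x)=\log(q/(Kx))$. Choose the partitions so as to
minimise
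\[
\Psi=\sum_z\psi(\nu[z])
=\sum_\rho\nu(\rho)\sum_{z\in P(\rho)}\log\frac{eq}{K\nu[z]} .
\]
All logarithms on the right are positive.

Inequality \eqref{eq-spread} is clear if $|I|=1$ or $\nu[I]=0$. Otherwise let
$x=\nu[I]$, and merge the clusters of $I$ in every run that has all of them.
The term of $\Psi$ for their union grows by at most $\psi(x)$. By concavity,
the term for each $z\in I$ drops by at least $x\psi'(\nu[z])$. Minimality gives
\[
\log\frac{eq}{Kx}\ \ge\ \sum_{z\in I}\log\frac{q}{K\nu[z]},
\]
which is \eqref{eq-spread}.

There are $O(\kappa n)$ items altogether. Comparing with the partitions into
singletons and using the concavity of $\psi$, we get
$\Psi\le q\log(O(q\kappa n/K))=O(q\log(\kappa w))$, which is $O(\eta\log N)$ by
\eqref{eq-small}. Call $z$ \emph{rare} if $\nu[z]<1/(KN^{1/4})$. For a run with
a rare cluster, the inner sum in $\Psi$ exceeds $\frac14\log N$. So for small
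$\eta$ at most $1/5$ of the runs have a rare cluster.

At most $qKN^{1/4}$ clusters are not rare, and each contains at most $q^2$
pairs of facts. Two different atoms involve at least $r+1$ variables, so two
given distinct facts are used together by at most $a^2N^{k-r-1}$ injective
answers. Since $K\le bN^r$, the runs that have no rare cluster and are not
separated number at most
\[
qKN^{1/4}\cdot q^2\cdot a^2N^{k-r-1}=O(q^3mN^{-1/2})=o(m/T).\qedhere
\]
\end{proof}

We fix these choices for every typical structure. The set of popular cells can
take only $e^{O(qKw)}$ values. Hence there is a set $\cE$ of typical structures,
all with the same popular cells, such that $\Pr_0(\cE)\ge e^{-O(qKw)}$. From
now on $\cA$ is drawn from $\Pr_0$ conditioned on $\cE$. The numbers $\nu[z]$
thus become random variables.

\subsection{Conditioning on a sample.}

Given $\cA$, make independent draws $Z_1,Z_2,\dots$, each equal to $z$ with
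probability $\nu[z]/q$ and to a blank symbol with the remaining probability. A
draw has at most $e^B$ possible values, where $B=O(qw)=O(w^2)$. When $\cA$ is
not given, the draws are exchangeable but dependent.

By exchangeability, the conditional entropies $h_i=H(Z_{i+1}\mid Z_1,\dots,Z_i)$
are nonincreasing, and they lie in $[0,B]$. So there is $i\le w^5qK$ with
$h_i-h_{i+qK}\le B/w^5$. Fix such an $i$ and put
\[
S=(Z_1,\dots,Z_i),\qquad Y=(Z_{i+1},\dots,Z_{i+qK}),\qquad
\pi(z)=\Ex\bigl[\nu[z]\bigm|S\bigr].
\]
Let $\mu_S$ be the distribution of $Y$ given $S$, and let $\mu'_S$ be the
product of its marginals. Under $\mu_S'$ the $qK$ entries are independent, and
each equals $z$ with probability $\pi(z)/q$. By the chain rule,
\begin{equation}\label{eq-pin}
\Ex\,D(\mu_S\|\mu'_S)=\sum_{j=0}^{qK-1}(h_i-h_{i+j})\le\frac{qKB}{w^5}
=O(K/w^2).
\end{equation}

The sample $S$ may reveal some facts of $\cA$. The next lemma shows that these
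facts touch few runs. An \emph{anchor} of a set $z$ of items is a fact in $z$
or the address of a cell in $z$.

\begin{lem}\label{lem-clean}
For each value of $S$ one can declare some sets of items \emph{clean} so that
the following hold.
\begin{enumerate}[(i)]
\item The expected fraction of runs with a cluster that is not clean is $o(1)$.
\item For every address or fact $u$ and every set $F$ of facts, the sum of
$K\pi(z)$ over the clean sets $z\supseteq F$ with anchor $u$ is at most
$2p^{|F|/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
We first define a set $\Phi\subseteq\cA$ of facts, depending on $\cA$ and $S$,
such that for all values of $S$ and all $F$,
\begin{equation}\label{eq-dense}
\Pr(F\subseteq\cA\text{ and }F\cap\Phi=\emptyset\mid S)\le p^{|F|/2}.
\end{equation}
The values of $S$ of probability less than $e^{-iB}/n$ have total probability
at most $1/n$. For these, let $\Phi$ consist of all facts of $\cA$. Fix any
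other value of $S$. By Bayes' rule,
\[
\Pr(\cA\mid S)\le e^\Lambda\Pr\nolimits_0(\cA),\qquad\text{where }
\Lambda=iB+\log n+O(qKw)=O(n/w^3).
\]
Start with $\cG=\cE$ and repeat the following as long as
$\Pr(\cG\mid S)\ge1/n$. Take an inclusion-maximal set $\Phi$ with
$\Pr(\Phi\subseteq\cA\mid S,\cG)\ge p^{|\Phi|/2}$, which exists because the
empty set qualifies. Assign $\Phi$ to all structures of $\cG$ that contain it,
and remove them from $\cG$. To each structure left at the end, assign the set
of all its facts.

By maximality, \eqref{eq-dense} holds conditionally on each removed part. It
holds trivially on the part left at the end, and so it holds. Each set $\Phi$
chosen in the loop satisfies $p^{|\Phi|/2}\le ne^\Lambda p^{|\Phi|}$.
Therefore $|\Phi|=O(n/w^3)$ with probability at least $1-2/n$. In that event,
\eqref{eq-fact} and the Cauchy--Schwarz inequality give
\[
\sum_{z:\,z\cap\Phi\ne\emptyset}\nu[z]\le\frac{4T}{m}\sum_{f\in\Phi}\deg(f)
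\le4T\sqrt{C|\Phi|/n}=O(w^{-1/2}).
\]
The left side never exceeds $q$, so its expectation is $o(1)$.

Let $\pi^*(z)=\Ex[\nu[z]\cdot\mathbf 1_{z\cap\Phi=\emptyset}\mid S]$, and
declare $z$ clean if $\pi(z)\le2\pi^*(z)$. If $z$ is not clean then
$\pi(z)\le2(\pi(z)-\pi^*(z))$. So the expectation in (i) is at most
$2\,\Ex\sum_z(\pi(z)-\pi^*(z))$, which we have just shown to be $o(1)$.

For (ii), note that in every structure the sum of $\nu[z]$ over the sets with
anchor $u$ is at most $1/K$. Moreover, a cluster that contains $F$ and avoids
$\Phi$ can exist only when the event in \eqref{eq-dense} occurs. So the sum of
$K\pi^*(z)$ over the sets in (ii) is at most $p^{|F|/2}$.
\end{proof}

Given $S$, a run is \emph{good} if it is separated and all its clusters are
clean. Let $\cP_S$ be the set of all families $P(\rho)$, where $\rho$ is a good
run of \emph{any} structure in $\cE$. This set depends on $S$ only. An
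\emph{occurrence} of $P\in\cP_S$ in $Y$ is a set of $|P|$ positions whose
entries are exactly the clusters of $P$. Let $M=M(S,Y)$ be the largest number
of pairwise disjoint occurrences of members of $\cP_S$. We show that $M$ is
large under $\mu_S$ and small under $\mu_S'$.

\begin{lem}\label{lem-many}
$\Ex\,M\ge K/(120q)$.
\end{lem}

\begin{proof}
Fix $\cA$ and $S$, and let $g$ be the fraction of runs of $\cA$ that are good.
The entries of $Y$ are now independent, and the expected number of entries
equal to $z$ is $K\nu[z]$. Consider the graph whose vertices are the pairs
$(\rho,O)$, where $\rho$ is a good run of $\cA$ and $O$ is an occurrence of
$P(\rho)$. Two vertices are adjacent if their occurrences intersect. The
independence number of this graph is at most $M$. Give $(\rho,O)$ the weight
\[
\nu(\rho)\Big/\prod_{z\in P(\rho)}K\nu[z].
\]
Let $X_1$ be the sum of the weights. Let $X_2$ be the sum of the products of
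weights over the ordered pairs of equal or adjacent vertices.

A family of $J\le q$ clusters can be placed injectively among the $qK$
positions in at least $\frac12(qK)^J$ ways. Hence $\Ex X_1\ge g/2$.

Now take runs $\rho,\rho'$ and a nonempty family
$I\subseteq P(\rho)\cap P(\rho')$. The expected number of pairs of occurrences
of $P(\rho)$ and $P(\rho')$ whose common positions carry exactly the clusters
of $I$ is at most
\[
\prod_{z\in P(\rho)}K\nu[z]\prod_{z\in P(\rho')\setminus I}K\nu[z].
\]
Summing over $\rho'$ and applying \eqref{eq-spread},
\[
\Ex X_2\le\sum_\rho\nu(\rho)\sum_{\emptyset\ne I\subseteq P(\rho)}
\frac{\nu[I]}{\prod_{z\in I}K\nu[z]}
\le\frac{eq}{K}\Bigl(1+\frac1q\Bigr)^q\le\frac{e^2q}{K}.
\]
By (F2) we have $X_1\le\sqrt{MX_2}$. The Cauchy--Schwarz inequality then gives
$\Ex[M\mid\cA,S]\ge(\Ex X_1)^2/\Ex X_2\ge g^2K/(4e^2q)$. By
Lemmas~\ref{lem-cluster} and~\ref{lem-clean}(i) we have $\Ex\,g\ge1/2$, and so
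$\Ex\,g^2\ge1/4$. The lemma follows because $16e^2<120$.
\end{proof}

The bound on the memory and the fact that petal variables are shared are used
in the next lemma.

\begin{lem}\label{lem-count}
For every value of $S$ we have
$\ \sum_{P\in\cP_S}\prod_{z\in P}K\pi(z)\le1$.
\end{lem}

\begin{proof}
For each $P\in\cP_S$ fix a structure in $\cE$ and a good run $\rho$ of it with
$P=P(\rho)$. List the clusters of $P$ as $z_1,\dots,z_J$. Those containing a
cell come first, in the order in which the run first probes one of their cells.
The others follow in any order.

Consider a selected answer of $\rho$, and its facts for the atoms that contain
a petal variable. These facts lie in different clusters. We call the one in the
latest cluster the \emph{closing fact} of the answer. Each entry of the closing
fact is the value of some variable. If this is not a petal variable, the value
is common to all selected answers. If it is a petal variable, then it occurs in
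another atom, and the value appears in a fact of an earlier cluster.

Let $F_j$ be the set of closing facts in $z_j$. An atom with a petal variable
yields different facts for different selected answers. So a fact is closing for
at most $a$ answers, and
\begin{equation}\label{eq-closing}
|F_1|+\dots+|F_J|\ge\ell/a .
\end{equation}

The \emph{hint} of $P$ consists of the following data.
\begin{itemize}
\item The state of the enumerator at the start of $\rho$, the number $J$, and
the values of the variables that are not petal variables.
\item For each cluster with a cell, the rank, among the probes of $\rho$, of the
first probe to this cluster.
\item For each cluster without a cell, the rank of an output of $\rho$ and an
atom that together yield a fact of this cluster.
\item For each $j$ and each fact in $F_j$, its relation symbol and a pointer for
each of its entries. The pointer designates a variable that is not a petal
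variable, or an entry in the sorted list of the facts of
$z_1\cup\dots\cup z_{j-1}$.
\end{itemize}
There are at most $2^{sw}(bN)^kq^{O(q)}$ hints, where the implied constant
depends only on $k$, $a$ and $r$. Since $q\log q\le w$ and $bN\le2^w$, the
number of hints multiplied by $2^q$ is at most $e^{C_0sw}$, for a constant
$C_0$ depending only on $k$, $a$ and $r$. This is the constant used in the
definition of $\ell$.

The hint determines the numbers $|F_j|$. The hint and $z_1,\dots,z_{j-1}$
determine the set $F_j$. They also determine an anchor of $z_j$, as follows.
Simulate the enumerator from the given state. Answer its probes using the
popular cells, which are the same throughout $\cE$, and the cells in
$z_1,\dots,z_{j-1}$. Answer $0$ at all other addresses. If $z_j$ contains a
cell, the simulation is correct until the first probe to $z_j$, and so it
produces the address of that probe. If $z_j$ contains no cell, the simulation
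is correct for the whole run. It produces all the outputs, and hence a fact of
$z_j$.

Fix a hint, and sum $\prod_jK\pi(z_j)$ over the families with this hint. We sum
first over $z_J$, then over $z_{J-1}$, and so on. By Lemma~\ref{lem-clean}(ii),
the sum over $z_j$ contributes a factor of at most $2p^{|F_j|/2}$, whatever the
earlier clusters are. By \eqref{eq-closing} the result is at most
$2^qp^{\ell/(2a)}$. The sum over all hints is therefore at most
\[
\exp\Bigl(C_0sw-\frac{\ell\log N}{8a^2}\Bigr)\le1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-main}]
Fix $S$. By Lemma~\ref{lem-count}, the expected number of occurrences under
$\mu'_S$ is at most $1$. Under $\mu_S'$, events that concern disjoint sets of
positions are independent. Hence $M\ge j$ has probability at most $1/j!$, and
$\Ex_{\mu'_S}e^M\le e^e$. We apply (F3) for each value of $S$, take the average
and use \eqref{eq-pin}. This gives
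\[
\Ex\,M\le O(K/w^2)+e .
\]
Lemma~\ref{lem-many} gives $\Ex\,M\ge K/(120w)$. Since $K\ge N$ and
$\log N\le w\le N^\eta$, these two bounds are incompatible for large $N$. So
\eqref{eq-main} holds.
\end{proof}

\section{Query enumeration.}

We first restate the lower bound for compact schemes and show how to transfer
it to other queries.

\begin{lem}\label{lem-uniform}
No uniform query has a compact scheme with grouped output. In particular, a
uniform query without private variables has no compact scheme.
\end{lem}

\begin{proof}
Take $b=1$, so that $\log n=\Theta(\log N)$. By storing $\|\cA\|$ in the state
we obtain a single enumerator for all typical structures. A compact scheme then
satisfies the hypotheses of Proposition~\ref{prop-main} with $s$ and $t$
constant, $w=O(\log N)$ and $\kappa=N^{o(1)}$. The left side of \eqref{eq-main}
is $o(\log N)$, a contradiction.
\end{proof}

The lemma covers every connected graph pattern of minimum degree at least two,
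whatever its self-joins. The same computation shows that with constant memory
and an index of size $n(\log n)^{O(1)}$ the delay is
$\Omega(\log n/\log\log n)$, even on average over the answers.

The following reduction is the usual one~\cite{BDG07,BB13,BGS20}.

\begin{lem}\label{lem-reduce}
Let $\phi$ be a self-join-free conjunctive query and $\chi$ a self-join-free
uniform query. Suppose that each variable of $\phi$ is labelled with a possibly
empty tuple of variables of $\chi$, so that:
\begin{enumerate}[(a)]
\item for each variable of $\chi$, the variables of $\phi$ whose label contains
it form a connected set that includes a free variable;
\item for each atom of $\phi$, the variables in its labels all belong to one atom
of $\chi$;
\item each atom of $\chi$ has exactly the variables found in the labels of some
atom of $\phi$.
\end{enumerate}
Then a compact scheme for $\phi$ yields a compact scheme for $\chi$, in which
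an answer is output when the corresponding answer of $\phi$ is.
\end{lem}

\begin{proof}
Given $\cA$, we build a structure $\cB$ whose elements are tuples of elements
of $\cA$, numbered in lexicographic order. For each atom of $\phi$ choose an
atom of $\chi$ as in (b). Every fact of $\cA$ for the chosen atom gives values
to the labels, and we put the resulting fact in $\cB$. Thus
$\|\cB\|=O(\|\cA\|)$.

An answer of $\chi$ gives a satisfying assignment of all variables of $\phi$,
by evaluating the labels. Conversely, by (a) a satisfying assignment over $\cB$
gives a single value to each variable of $\chi$, and by (c) these values form
an answer of $\chi$. By (a) again, they can be read from the free variables. So
the answers correspond bijectively. The index for $\cA$ is the index for $\cB$
together with a table that decodes the elements of $\cB$. Translating an answer
takes a constant number of probes and words.
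\end{proof}

When we use this lemma, the variables that are not mentioned get the empty
label.

\begin{proof}[Proof of Theorem~\ref{thm-join}]
Suppose that the free part of $\phi$ has a chordless cycle $v_1,\dots,v_j$ with
$j\ge4$. Label $v_1$ with $x$, $v_2$ with $y$, and $v_3,\dots,v_j$ with $z$. An
atom meets the cycle in at most two consecutive variables, so
Lemma~\ref{lem-reduce} applies with the triangle query as $\chi$.

Otherwise some clique of free variables is contained in no atom. Let $U$ be a
minimal such clique. Then $|U|\ge3$, and each subset of $U$ of size $|U|-1$ is
the intersection of $U$ with an atom. Let $\chi$ be the self-join-free join
query on $U$ with one atom for each of these subsets, and label each variable
of $U$ with itself. Again Lemma~\ref{lem-reduce} applies.

In both cases $\chi$ is uniform and has no private variable. By
Lemma~\ref{lem-uniform}, $\phi$ has no compact scheme. For the second statement
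it remains to recall that acyclic join queries are in \CDlin~\cite{BDG07}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-conj}]
The query $\phi_\square$ is uniform and has no private variable, so the lower
bound is Lemma~\ref{lem-uniform}.

The algorithm uses a known idea, namely that self-joins create easy answers
which pay for the search for the others~\cite{BGS20,CS23}. Precompute the lists
of successors and predecessors for $E$, and the list of elements that have a
successor. Go through the triples $(x,y,x')$ with $E(x,y)\wedge E(x',y)$ in
three nested loops, with $x$ outermost. Keep a bucket for each $x'$, which is
emptied, by means of a time stamp, when it is first used for a new $x$. At
$(x,y,x')$, output $(x,y,x',y)$. Then output $(x,y,x',y')$ and $(x,y',x',y)$ for
each $y'$ in the bucket of $x'$, and add $y$ to this bucket. Every answer is
output once and the delay is constant. The bucket of $x'$ holds only successors
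of $x'$, so the memory is linear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-lex}]
Suppose that no atom contains $V_i\cup\{x_i\}$. If this set is a clique, the
free part is not acyclic and Theorem~\ref{thm-join} applies. Otherwise it
contains two nonadjacent variables $x_h,x_j$ with $h<j\le i$. They are joined
by a path with no inner vertex among $x_1,\dots,x_j$. A shortest such path has
no chord. Label $x_h$ with $x$, $x_j$ with $(y,z)$, and the inner vertices with
$z$. Lemma~\ref{lem-reduce} applies with
$\chi(x,y,z)=R_1(x,z)\wedge R_2(y,z)$. The lexicographic order on the answers
of $\phi$ becomes the lexicographic order on $(x,y,z)$. As $x$ and $y$ are the
private variables of $\chi$, this order is grouped. By Lemma~\ref{lem-uniform}
there is no compact scheme.

The converse is the standard factorised enumeration~\cite{BDG07,OZ15}. Let
$\phi$ be well ordered. For each $i$ store the projection $T_i$ of $\phi(\cA)$
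on $V_i\cup\{x_i\}$, sorted lexicographically. It has at most $\|\cA\|$ rows.
After deleting $x_1,\dots,x_{i-1}$, the component of $x_i$ is adjacent exactly
to the variables of $V_i$. So two satisfying assignments that agree on $V_i$
can exchange their values on this component. Hence, given values for
$x_1,\dots,x_{i-1}$ that extend to an answer, the possible values of $x_i$ are
those in the rows of $T_i$ that agree with them on $V_i$. These rows form a
nonempty interval. If $V_i$ is empty, the interval is all of $T_i$. Otherwise
let $x_j$ be the last variable of $V_i$. Then $V_i\subseteq V_j\cup\{x_j\}$,
and each row of $T_j$ can store a pointer to the interval. Nested loops with
$k$ pointers now list the answers in order, with constant delay.

If $\phi$ is acyclic, the facts that take part in a satisfying assignment can
be found in linear time~\cite{Yannakakis81}. The tables and pointers are then
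obtained by projecting and sorting, again in linear time~\cite{Grandjean96}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-sparse}]
For (i), take $b=\lceil2^{(\log_2N)^{5/4}}\rceil$. The random structures have
degree less than $N\le2^{(\log_2(bN))^{4/5}}$, so they belong to the class. An
algorithm witnessing membership in \CDlin would satisfy the hypotheses of
Proposition~\ref{prop-main} with $s$, $t$ and $\kappa$ constant and
$w=O((\log N)^{5/4})$. As $k=3$, the left side of \eqref{eq-main} would be
$O((\log N)^{3/4}\log\log N)$, which is impossible.

For (ii), we use that for such a class there is $j\ge1$ such that replacing
every edge of any graph by a path of length $j$ gives a member of the
class~\cite{NO11}. View an instance of the triangle query as a tripartite graph
on three copies of its domain, give each copy its own colour, and make this
replacement. The size grows by a constant factor. The triangles are the triples
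of vertices of the three colours that are pairwise at distance $j$. This is a
first-order query, and a compact scheme for it would contradict
Lemma~\ref{lem-uniform}.
\end{proof}

\section{Conclusion}

We have shown, without any complexity hypothesis, that acyclicity characterises
the self-join-free join queries in \CDlin, and that evaluation in time linear
in the input and the output does not imply membership in this class.
Theorem~\ref{thm-conj} also shows that the constant memory requirement in its
definition is a real restriction.

Our bound $\Omega(\log n/\log\log n)$ on the delay is close to the limit of
current methods. A bound $\omega(\log n)$ would apply to the static problem of
finding the answer that follows a given one, and we know of no such cell probe
bound for an explicit problem with polynomially many queries and linear space.
Three cases remain outside our results: enumeration with a large writable
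memory, the query $\exists z\,(R_1(x,z)\wedge R_2(y,z))$ when the order of the
output is free, and queries whose only difficulty is the time needed to build
a small index.

\end{document}
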